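# Stable determination of the Lamé moduli and the density from local Cauchy data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an inhomogeneous isotropic elastic body in dimension $n\ge3$, at rest or vibrating at one frequency. We prove that Cauchy data on an arbitrary open portion of the boundary determine both Lamé moduli and, at nonzero frequency, the density, with a logarithmic stability estimate. The coefficients need not be close to constants or known near the boundary, and the frequency may be resonant. We also show that the same data determine an inclusion together with the unknown medium around it.

## 1. Introduction

This paper concerns the recovery of an isotropic elastic body $\Omega\subset\mathbb R^n$, $n\geq3$, from displacements and tractions on an open portion $\Sigma$ of its boundary. The rest of the boundary is clamped. The displacement solves
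$$\mathcal Lu:=\operatorname{div}(\mathbb C\nabla u)+qu=0,\qquad \mathbb C\nabla u=\lambda(\operatorname{div}u)I+\mu(\nabla u+\nabla u^T).\tag{1.1}$$
The static case is $q=0$. A body of density $\varrho$ at frequency $\omega$ has $q=\omega^2\varrho$. The inverse problem is to find $\mathbf m=(\lambda,\mu,q)$ from the Cauchy data on $\Sigma$.

For a scalar Schrödinger type equation, Foschiatti and Sincich [10] proved that local Cauchy data determine an inclusion with logarithmic stability. They follow the singular solution method of Isakov [13] and Alessandrini and Di Cristo [1], which has also been carried out for elasticity [2]. This method requires the background to be known, because information is propagated through it. Removing that requirement means solving the full coefficient problem with local data. For smooth scalar equations, uniqueness in that problem was announced in a recent preprint of OpenAI [18].

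Less is known for (1.1). With static data on the whole boundary, uniqueness was proved for $\mu$ close to a constant by Nakamura and Uhlmann [16] and Eskin and Ralston [9], and in the plane by Imanuvilov and Yamamoto [12]. A second preprint of OpenAI [19] announces uniqueness without smallness in three dimensions, again for static data on the whole boundary. With partial data there are results for constant $\mu$ [11] and for piecewise constant coefficients on a known partition [6].

We prove uniqueness for all three coefficients from an arbitrary $\Sigma$, together with the estimate
$$\|\mathbf m_1-\mathbf m_2\|_{L^\infty(K)}\le C\,|\log d(\mathcal C_1,\mathcal C_2)|^{-\gamma}\tag{1.2}$$
on compact sets $K\subset\Omega\cup\Sigma$. Here $d$ is the distance between the spaces of Cauchy data. To our knowledge (1.2) is new even when $\Sigma=\partial\Omega$, $K=\overline\Omega$ and $q=0$. Already for the scalar problem the rate cannot be better than logarithmic [15].

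The proof has four steps.

i) The data pair the solutions of the two systems. At the edge of the region where paired solutions nearly agree, quantitative Runge approximation turns this pairing into an operator $T$ on local solutions.

ii) The Lamé system has two reductions to systems with principal part $\Delta$, one by derivatives [5, 22] and one by potentials [9]. The measurements do not directly give the Cauchy data of either. We apply the first reduction to one medium and the second to the other, and $T$ then links the two reduced systems.

iii) We show that the linking operator is approximately a first order differential operator. An estimate on the product space, weighted by the distance of a negatively curved metric, localizes it with an exponentially small error. An estimate on small spheres then bounds its order.

iv) An algebraic argument shows that such an operator must come from the identity, and that the coefficients agree.

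The idea of continuing a transfer of solutions to shrinking spheres, and of bounding it by comparing raising and lowering operators, is due to [18]. That comparison has its origin in tensor tomography, see [20]. Step i) adapts the common basis method [23] and the duality argument of [21]. The product estimate is modelled on Berndtsson's curvature computation [7]. No result of [18] or [19] is used.

Section 2 states the main theorem. Section 3 deduces it from two propositions, which are proved in Section 4. Section 5 treats inclusions.

## 2. Main Result

### 2.1 Notation and definitions

$B_r(x)$ is the open Euclidean ball and $B_r=B_r(0)$. For a vector field $u$ we set $du=(\partial_iu_j-\partial_ju_i)_{ij}$ and
$$\Psi u=(u,\operatorname{div}u,du).$$
A system is *of Laplace type* if it has the form $\Delta I+\sum_iM_i(x)\partial_i+M_0(x)$ with real square matrices $M_i$. Interior elliptic estimates are used without comment.

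### 2.2 A priori information

i) *Domain.* $\Omega\subset\mathbb R^n$, $n\ge3$, is a bounded domain with smooth boundary.

ii) *Accessible portion.* $\Sigma\subset\partial\Omega$ is relatively open and nonempty.

iii) *Coefficients.* The functions $\lambda,\mu,q$ are real and satisfy
$$\mu\ge E^{-1},\qquad n\lambda+2\mu\ge E^{-1},\tag{2.1}$$
$$\|\mathbf m\|_{C^k(\overline\Omega)}\le E.\tag{2.2}$$

In particular $\lambda+\mu\ge(1-2/n)E^{-1}$. The *a priori data* are $\Omega$, $\Sigma$ and $E$.

### 2.3 Local Cauchy data and the main result

Let $H^{1/2}_{00}(\Sigma)$ be the closure in $H^{1/2}(\partial\Omega;\mathbb R^n)$ of the fields compactly supported in $\Sigma$. The local Cauchy data are
$$\mathcal C=\big\{(u|_{\partial\Omega},(\mathbb C\nabla u)\nu|_\Sigma):\ u\in H^1(\Omega),\ \mathcal Lu=0,\ u|_{\partial\Omega}\in H^{1/2}_{00}(\Sigma)\big\},$$
a subspace of $H^{1/2}_{00}(\Sigma)\times H^{1/2}_{00}(\Sigma)'$. As in [3, 10], two such spaces are compared by their aperture
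$$d(\mathcal C_1,\mathcal C_2)=\max_{i\ne j}\ \sup\{\operatorname{dist}(h,\mathcal C_j):h\in\mathcal C_i,\ \|h\|=1\}.$$
If the local Dirichlet-to-Neumann maps exist, $d$ is at most the norm of their difference.

**Theorem 2.1.** *There is an integer $k=k(n)$ with the following property. For every compact $K\subset\Omega\cup\Sigma$ there are $C,\gamma>0$, depending only on $K$ and the a priori data, such that if $\mathbf m_1,\mathbf m_2$ satisfy (2.1)–(2.2) and $d(\mathcal C_1,\mathcal C_2)\le\varepsilon<1$, then*
$$\|\lambda_1-\lambda_2\|_{L^\infty(K)}+\|\mu_1-\mu_2\|_{L^\infty(K)}+\|q_1-q_2\|_{L^\infty(K)}\le C|\log\varepsilon|^{-\gamma}.$$
*In particular, $\mathcal C_1=\mathcal C_2$ implies $\mathbf m_1=\mathbf m_2$ in $\overline\Omega$.*

When $\Sigma=\partial\Omega$ one may take $K=\overline\Omega$. We do not compute $k$ or $\gamma$, and we claim no rate up to the inaccessible boundary.

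## 3. Proof of Theorem 2.1

Put $N=|\log\varepsilon|$, which we may assume large. Positive constants $C,c$ do not depend on $N$ or on the pair of media. A quantity is *small* if it is $O(N^{-c})$, and *negligible* if it is $O(\exp(-N^c))$. For linear expressions these words are understood relative to the norm of the argument. The letter $\eta$ denotes a negligible number. We take $k_0=k_0(n)$ large, and then $k$ large in terms of $k_0$.

### 3.1 Preliminary lemmas

Expanding (1.1) gives
$$\mu^{-1}\mathcal Lu=\Delta u+\nabla(\Pi u)+\mathsf R(x)\Psi u,\qquad \Pi u=\frac{\lambda+\mu}{\mu}\operatorname{div}u+2u\cdot\nabla\log\mu,\tag{3.1}$$
where $\mathsf R(x)$ is a matrix.

**Lemma 3.1.** *There are Laplace type systems $\mathcal M,\mathcal M'$, with coefficients depending on $\mathbf m$ and its derivatives up to order three, such that:*

*(a) if $\mathcal Lu=0$, then $\mathcal M\Psi u=0$;*

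*(b) if $V=(w,\psi)$ solves $\mathcal M'V=0$, then $\Xi V:=w+\nabla\psi$ solves (1.1), and $\Psi\Xi V$ is a first order differential expression in $V$;*

*(c) if $\mathcal Lu=0$ and $-\Delta\psi=\Pi u$, then $\mathcal M'(u-\nabla\psi,\psi)=0$.*

*Proof.* By (3.1), $\Delta u$ is of first order in $\Psi u$. Applying $d$ removes the gradient term, so the same holds for $\Delta du$. Applying the divergence and substituting for $\Delta u$, the same holds for $\frac{\lambda+2\mu}{\mu}\Delta\operatorname{div}u$. This proves (a).

For (b) and (c) consider the system
$$\Delta\psi+\Pi\,\Xi V=0,\qquad \Delta w+\mathsf R\Psi\Xi V=0.$$
In the first equation $\Delta\psi$ has total coefficient $(\lambda+2\mu)/\mu$, so $\Delta\psi$ is of first order in $V$. Hence so is $\Psi\Xi V=(w+\nabla\psi,\operatorname{div}w+\Delta\psi,dw)$, and the system is equivalent to one of Laplace type. Both claims now follow from (3.1). ∎

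Solutions of Laplace type systems with bounded coefficients satisfy the three spheres inequality
$$\|U\|_{L^2(B_{r_2})}\le Cr_1^{-C}\|U\|_{L^2(B_{r_1})}^{\alpha}\|U\|_{L^2(B_{r_3})}^{1-\alpha},\qquad \alpha=\frac{\log(r_3/(C_0r_2))}{\log(r_3/r_1)},\tag{3.2}$$
for $r_1<r_2<r_3/C_0$ and $r_3\le c$. This is the usual consequence of the Carleman estimate with weight comparable to $|x|^{-\tau}$ [8], applied to each component. By Lemma 3.1(a) it also holds for (1.1); compare [4]. Chains of balls then give Hölder *propagation of smallness* from a ball to any compact subset of a connected open set. The exponent does not deteriorate when the configuration is scaled down.

The next two lemmas are proved in Section 4.1.

**Lemma 3.2.** *There is a fixed bounded domain $\Omega_0\supset\Omega\cup K$, with $D_0=\Omega_0\setminus\overline\Omega\neq\emptyset$, to which $\mathbf m_1,\mathbf m_2$ extend with uniform $C^{k_0}$ bounds and uniform bounds of the form (2.1). The operators $\mathcal L_j:H^1_0(\Omega_0)\to H^{-1}(\Omega_0)$ have symmetric inverses $G_j$ with $\|G_j\|\le C$, and*
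$$\|\mathbf m_1-\mathbf m_2\|_{L^\infty(D_0)}+\|G_1-G_2\|_{L^2(D_0)\to L^2(D_0)}\le C\varepsilon^c.$$

Fix a ball $B^*\Subset D_0$. Unless otherwise stated, sources $f$ belong to $L^2(B^*)$.

**Lemma 3.3.** *Let $1\le l\le n$ and let $x$ range over a compact subset of $\Omega_0\setminus\overline{B^*}$. Every $l$-jet $J$ at $x$ which satisfies $\partial^\alpha\mathcal L_2u(x)=0$ for $|\alpha|\le l-2$ is the jet of some $G_2f$ with $\|f\|\le C|J|$.*

### 3.2 Proof of Theorem 2.1

Call a point of $\Omega_0\setminus\overline{B^*}$ *good* if it has a neighbourhood in which, for all admissible pairs with $N$ large, $\mathbf m_1-\mathbf m_2$ is small and
$$|G_1f(x)-G_2f(x)|\le\delta\sup_{B_\delta(x)}|G_2f|+\eta\|f\|\qquad\text{for all }f,\tag{3.3}$$
with $\delta=N^{-c}$. The set of good points is open and does not depend on the pair. By Lemma 3.2 and interpolation it contains $D_0\setminus\overline{B^*}$. Add $\overline{B^*}$ to this set, and let $\mathcal U$ be the component containing $B^*$.

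In the following propositions, $x_0\in\Omega_0\cap\partial\mathcal U$ lies on the boundary of a ball contained in $\mathcal U$.

**Proposition 3.4.** *There are a fixed ball $O$ centred at $x_0$, a small number $r\ge N^{-1}$ and a function $A$ with $\|A\|_{L^2(O)}\le C$ such that, for all $f$,*
$$|\Psi G_1f(x)|\le A(x)\,r^{-3/2}\sup_{B_r(x)}|G_2f|+\eta\|f\|,\qquad x\in O.\tag{3.4}$$

**Proposition 3.5.** *The point $x_0$ is good.*

*Proof of Theorem 2.1.* Suppose $\mathcal U\ne\Omega_0$. Choose a point of $\mathcal U$ which is closer to $\Omega_0\cap\partial\mathcal U$ than to $\partial\Omega_0$. The largest ball in $\mathcal U$ with this centre touches $\partial\mathcal U$ at some $x_0\in\Omega_0$. By Proposition 3.5, $x_0\in\mathcal U$, a contradiction. Thus every point of $K$ is good, and a finite covering gives the estimate. Letting $\varepsilon\to0$ gives uniqueness. ∎

## 4. Proofs of technical propositions

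### 4.1 The construction of the Green operators

*Proof of Lemma 3.2.* Let $(x',t)$ be normal coordinates at $\partial\Omega$, with $t>0$ in $\Omega$. Take a nonzero function $0\le\beta\in C_c^\infty(\Sigma)$ of small size, positive on $K\cap\Sigma$, and put $\Omega_0=\Omega\cup\{-\beta(x')<t\le0\}$.

**First step (invertibility).** Consider extensions with the stated bounds, and fix a nonzero $0\le\chi_0\in C_c^\infty(D_0)$. An element of the Dirichlet kernel of $\mathcal L_j+i\chi_0$ vanishes where $\chi_0>0$, and hence everywhere. By the analytic Fredholm theorem, both $\mathcal L_j+s\chi_0$ are invertible for some $s\in[0,1]$. By compactness in $C^{k_0-1}$, one can choose $s$ for each pair so that the inverses are uniformly bounded. We absorb $s\chi_0$ into $q_1$ and $q_2$.

**Second step (boundary values).** For solutions $u_j$ in $\Omega$ with Cauchy data $(f_j,g_j)\in\mathcal C_j$, put
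$$\mathcal A(u_1,u_2)=\int_\Omega(\mathbb C_1-\mathbb C_2)\nabla u_1:\nabla u_2-(q_1-q_2)u_1\cdot u_2=\langle g_1,f_2\rangle-\langle g_2,f_1\rangle.$$
The last form vanishes on $\mathcal C_2\times\mathcal C_2$. Therefore
$$|\mathcal A(u_1,u_2)|\le C\varepsilon\|u_1\|_{H^1}\|u_2\|_{H^1}.\tag{4.1}$$
Let a dot denote the difference of two coefficients. We show by induction on $l\le k_0+2$ that $\partial_t^l\dot\lambda$, $\partial_t^l\dot\mu$ and $\partial_t^{l-2}\dot q$ are $O(\varepsilon^c)$ on compact subsets of $\Sigma$. Terms with $\dot q$ are omitted when $l<2$. For static boundary determination, compare [17].

In a chart of $\Sigma$ fix a covector $\xi\ne0$, of length $\kappa(x')$. Let $\mathbf n$ be the inner normal and $\zeta=i\xi^\sharp-\kappa\mathbf n$, so that $\zeta\cdot\zeta=0$. Consider
$$u_j=e^{i\xi\cdot x'/h}\sum_{m\le l+4}h^mU_{j,m}(x',t/h),$$
cut off in $t$, where $U_{j,m}(x',s)$ is $e^{-\kappa s}$ times a polynomial in $s$. The leading profile solves the system frozen at $x'$. This is a constant coefficient system in $s$ with characteristic roots $\pm\kappa$, so the later profiles can be found successively in the same class. We remove the remaining error with the inverse from the first step, for any fixed bounded method of extension.

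The induction hypothesis and Taylor's formula give
$$h^{1-l}\mathcal A(u_1,\bar u_2)=I_l+O(h+\varepsilon^ch^{-l}),$$
where $I_l$ involves only the leading profiles and the three derivatives in question. Taking $h$ to be a small power of $\varepsilon$ in (4.1) gives $I_l=O(\varepsilon^c)$.

Let $\phi(x')$ be a real cutoff. For $U_{j,0}=\phi\,a\,e^{-\kappa s}$ with $|a|=1$ and $a\cdot\zeta=0$,
$$I_l=\int\phi^2(2\kappa)^{1-l}\big(\vartheta\,\partial_t^l\dot\mu-\partial_t^{l-2}\dot q\big)\,dS .$$
Here $\vartheta=1$ if $a=\zeta/|\zeta|$, and $\vartheta=1/2$ if $a$ is orthogonal to $\xi^\sharp$ and $\mathbf n$. These two choices separate $\dot\mu$ from $\dot q$. Next take
$$U_{j,0}=\phi\Big(\mathbf n-\frac{\lambda_j+\mu_j}{\lambda_j+3\mu_j}s\zeta\Big)e^{-\kappa s}.$$
Its frozen divergence is $-2\kappa\mu_j(\lambda_j+3\mu_j)^{-1}\phi e^{-\kappa s}$, so $\partial_t^l\dot\lambda$ enters $I_l$ with a positive weight. All constants are polynomial in finitely many derivatives of $\phi$. Concentrating $\phi$ at a scale which is a small power of $\varepsilon$ gives the pointwise bounds.

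**Third step (extension).** Extend $\mathbf m_1$, and define $\mathbf m_2-\mathbf m_1$ in $D_0$ as its Taylor polynomial of degree $k_0$ in $t$. This is $O(\varepsilon^c)$. Now apply the first step. For $f,f'\in L^2(D_0)$, the number $\langle(G_1-G_2)f,f'\rangle$ is, up to sign, the integral defining $\mathcal A(G_1f,G_2f')$ taken over $\Omega_0$. Its part over $D_0$ is $O(\varepsilon^c)$, and (4.1) bounds its part over $\Omega$. ∎

*Proof of Lemma 3.3.* This is a standard duality argument, see [14, 18]. Let $\mathsf t$ be a distribution of order at most $l$, supported at $x$, which annihilates every $G_2f$. Then $w=G_2\mathsf t$, defined by transposition, vanishes in $B^*$. By unique continuation it vanishes in a punctured neighbourhood of $x$. Since $\mathcal L_2w=\mathsf t$, ellipticity shows that near $x$ the distribution $w$ is a combination of derivatives of $\delta_x$ of order at most $l-2$.

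This identifies the range of the jet map and shows that its rank is constant. The map depends continuously on $x$ and on the coefficients in $C^{k_0-1}$. Compactness gives the uniform bound. ∎

### 4.2 The transfer operator

**Lemma 4.1.** *Let $A:H\to H_0$ and $J:H'\to H_0$ be bounded operators between Hilbert spaces, with*
$$\|J^*\zeta\|\le C_*\|A^*\zeta\|^\beta\|\zeta\|^{1-\beta}.$$
*For $0<s<1$ there is a linear map $R_s:H'\to H$ with $\|AR_s-J\|\le C_*s^\beta$ and $\|R_s\|\le\|J\|/s$.*

*Suppose also that a linear map $S$ on $H$ satisfies*
$$\|Sh\|\le C(\|Ah\|+s\|h\|)^\alpha\|h\|^{1-\alpha},\qquad\alpha+\beta>1.$$
*Then $\|SR_s\|\le C$, and $\|Sh\|\le C\|v\|+Cs^\alpha\|h\|$ whenever $Ah=Jv$.*

*Proof.* Put $R_s=A^*(AA^*)^{-1}\mathbf 1_{[s^2,\infty)}(AA^*)J$. The hypothesis gives $\|\mathbf 1_{[0,\sigma^2)}(AA^*)J\|\le C_*\sigma^\beta$, and the first claims follow.

Split $R_sv$ into the pieces $h_\sigma$ belonging to the spectral intervals $[\sigma^2,4\sigma^2)$, with $\sigma=2^is\le\|A\|$. Then $\|Ah_\sigma\|+\sigma\|h_\sigma\|\le C\sigma^\beta\|v\|$. Hence $\|Sh_\sigma\|\le C\sigma^{\alpha+\beta-1}\|v\|$, and these bounds have a bounded sum. If $Ah=Jv$, then $h-R_sv=\mathbf 1_{[0,s^2)}(A^*A)h$, which gives the last claim. ∎

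**Moving the sources.** Let $B$ be a ball, and let $\mathcal T_0\Subset\mathcal T\Subset\mathcal U$ be connected open sets containing $\overline B\cup\overline{B^*}$. We call $\mathcal T$ a tube. Apply Lemma 4.1 with $H=L^2(B^*)$, $H'=L^2(B)$ and $H_0=L^2(\Omega_0\setminus\mathcal T_0)$. Here and in the next two applications, $A$ and $J$ are restrictions of $G_2$. The hypothesis is propagation of smallness for $G_2\zeta$ in $\mathcal T_0$.

Take $s=\eta^{1/2}$, where $\eta$ serves in (3.3) on all compact sets used below. We obtain $S_B:L^2(B)\to L^2(B^*)$ such that $\eta\|S_B\|$ is negligible and $G_2S_Bh-G_2h$ is negligible outside $\mathcal T_0$.

By (3.3), $u=G_1S_Bh$ is bounded by $C\|h\|$ on compact subsets of $\mathcal T\setminus\overline{\mathcal T_0}$. Let $\chi$ vanish near $\overline{\mathcal T_0}$ and equal one near $\Omega_0\setminus\mathcal T$. Since $\chi u=G_1[\mathcal L_1,\chi]u$,
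$$\|G_1S_Bh\|_{H^1(\Omega_0\setminus\mathcal T)}\le C\|h\|.\tag{4.2}$$

**The local geometry.** We choose in turn a large $R$, a larger $R'$, and a small length $\rho$, all independent of $N$. Use $\rho$ as the unit of length, and choose coordinates in which $x_0=e_n$ and the interior ball has outer normal $e_n$ there. Any given compact subset of $\{x_n<1\}$ then lies in $\mathcal U$ if $\rho$ is small. Constants may depend on $\rho$, but the exponents $\alpha,\beta$ below do not. Set
$$X=\{x_n>\tfrac12,\ |x|<2R\},\qquad Y=\{\tfrac18<|y|<2R'\},$$
$$X'=X\cap(\{x_n<0.9\}\cup B_{0.99}),\qquad X''=X\cap\{|x|>R\}.$$
The set $X_0=X\setminus(X'\cup X'')$ is a compact neighbourhood of $x_0$.

Let $B'=B_{1/4}$ and $B''=B_{R'/4}(-\frac32R'e_n)$. Join each to $B^*$ by a tube which first follows the negative $x_n$ axis. Within $B_{8R'}$ these tubes can be taken inside $\{|x'|<\frac13,\ x_n<\frac13\}$ and $\{x_n<-R'\}$ respectively. Let $s$ be negligible, with $s^2$ larger than all the errors in the construction of $S_{B'}$ and $S_{B''}$.

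*Choice of $R$.* Take $H=L^2(B')$, $H'=L^2(B_5)$, $H_0=L^2(B_{8R}\setminus B_{R/4})$, and $Sh=G_1S_{B'}h\in C^1(\overline{X''})$. By (3.2) in $B_{R/4}$, we have $\beta\to1$ as $R\to\infty$. By (4.2), $G_1S_{B'}h$ is bounded in $\{R/2<|x|<4R,\ x_n>-R/4\}$. By (3.3) it is at most $C(\|Ah\|+s\|h\|)$ in $B_{R/32}(2Re_1-Re_n/8)$. Propagation of smallness gives an exponent $\alpha$ independent of $R$. Fix $R$ so that $\alpha+\beta>1$.

*Choice of $R'$.* Take $H=L^2(B'')$, $H'=L^2(B_{2R'}\setminus B_{R'})$, $H_0=L^2(B_{4R})$, and $Sh=G_1S_{B''}h\in L^2(B_{3R})$. Propagation in $B_{4R'}\setminus\overline{B_{R'/2}}$ gives $\beta$ independent of $R'$. Using (3.3) in $B_{1/2}$, (4.2) in $B_{R'/2}$ and (3.2), we get $\alpha\to1$ as $R'\to\infty$. Fix $R'$ so that $\alpha+\beta>1$, and let $R_s$ be the resulting operator.

**Definition of $T$.** Let $\mathcal L_2v=0$ in $Y$, and let $\chi\in C_c^\infty(Y)$ equal one for $\frac14\le|y|\le R'$. Write $\mathcal L_2(\chi v)=h_{\rm in}+h_{\rm out}$ according to the two components of the support, and set
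$$Tv=G_1f_v,\qquad f_v=S_{B'}h_{\rm in}+S_{B''}R_sh_{\rm out}.$$
Let $\|v\|$ be the $L^2$ norm on a fixed, sufficiently large compact subset of $Y$. By (4.2) and Lemma 4.1, $|Tv|\le C\|v\|$ near $\overline X$. Also $G_2f_v-v$ is negligible near $\overline X$, so (3.3) gives
$$|Tv(x)-v(x)|\le\delta\sup_{B_{C\delta}(x)}|v|+\eta\|v\|\qquad\text{near }\overline{X'}.\tag{4.3}$$

Now move the inner transition of $\chi$ to $\{4<|y|<5\}$. This replaces $h_{\rm in}$ by some $h_{\rm mid}$, with $G_2h_{\rm in}=G_2h_{\rm mid}$ for $|y|\ge5$. The last claim of Lemma 4.1 gives
$$\|Tv\|_{C^1(\overline{X''})}\le C\|h_{\rm mid}\|+C\|h_{\rm out}\|+\eta\|v\|.\tag{4.4}$$
Finally, let $v=G_2f$. Applying (3.3) to $f_v-f$ shows that $Tv-G_1f$ is negligible in $X'$. By propagation of smallness,
$$TG_2f-G_1f\ \text{ is negligible in }C^1\text{ near }x_0.\tag{4.5}$$

**Passage to Laplace type systems.** Let $\mathcal M_1$ be the system $\mathcal M$ of the first medium, and $\mathcal M_2$ the system $\mathcal M'$ of the second. Then
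$$\mathbf T=\Psi\,T\,\Xi$$
maps solutions of $\mathcal M_2$ in $Y$ to solutions of $\mathcal M_1$ in $X$. We form $\Psi$ and $\Xi$ in the original variables and rescale only the argument of the fields. The lower order coefficients of $\mathcal M_j$ are therefore $O(\rho)$.

For $\delta^{1/2}\le r\le c$ and $x\in X'$, interpolating (4.3) with interior $C^2$ bounds gives
$$|\Psi(T-I)\Xi V(x)|\le C\delta^{1/2}r^{-2}\sup_{B_r(x)}|V|+\eta\|V\|.$$
By Lemma 3.1(b), $|\Psi\Xi V(x)|\le Cr^{-1}\sup_{B_r(x)}|V|$.

Now apply the inversion $x\mapsto3x/|x|^2$ and the Kelvin transform to both systems, and keep the same notation. The systems remain of Laplace type with coefficients $O(\rho)$. We have
$$|x_0|^2=9,\qquad X_0\subset\{|x|^2<10\},\qquad X''\subset B_{3/4}.$$
Let $\mathcal S$ be the space of solutions of $\mathcal M_2$ in $L^2(Y)$. For some $c_0>0$, with $\eta_0=\exp(-N^{c_0})$, every $V\in\mathcal S$ satisfies $|\mathbf TV|\le C\|V\|$ in $X$ and
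$$|\mathbf TV(x)|\le Cr^{-1}\sup_{B_r(x)}|V|+\eta_0\|V\|,\qquad x\in X',\quad N^{-c_0}\le r\le c,\tag{4.6}$$
$$|\mathbf TV(x)|\le C\|V\|_{L^2(Y\cap B_{3/4})}+\eta_0\|V\|,\qquad x\in X''.\tag{4.7}$$

### 4.3 Localization of the transfer operator

Let $\mathsf e(t)=\exp(-1/(1-t))$ for $t<1$, and $\mathsf e(t)=0$ otherwise. For $\ell\ge1$ and $t\ge0$ put
$$p_\ell(t)=\frac1{\ell^{-1}+\mathsf e(t)},\qquad F_\ell(t)=\int_0^tp_\ell .$$
The function $p_\ell(t)$ is nondecreasing in both variables and lies between $1/2$ and $\ell$. It equals $\ell$ for $t\ge1$, and it is bounded independently of $\ell$ on compact subsets of $[0,1)$. Moreover
$$\partial_\ell p_\ell=\ell^{-2}p_\ell^2,\qquad |p_\ell^{(j)}|\le C_jp_\ell^{9/8},\qquad p_\ell\le C(1+F_\ell)^2.\tag{4.8}$$
The second bound follows from $|\mathsf e^{(j)}|\le C_{j,\sigma}\mathsf e^{1-\sigma}$ for all $\sigma>0$. The third follows by integrating $(p_\ell^{1/2})'\le Cp_\ell$.

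Put $\theta(x)=F_\ell(|x|^2)$, and let $d_\ell$ be the distance of the complete metric $g=e^{2\theta}|dx|^2$ on $\mathbb R^n$. Fix $D\ge1$ which bounds the $d_\ell$-diameter of $B_{3/4}$ for all $\ell$.

The letter $\Lambda$ denotes a quantity of the form $e^{C\ell}$, where $C$ may change from one occurrence to the next. We assume $\ell\le c_1\log N$, with $c_1$ so small that every $\Lambda$ below is at most $N^{c_0/10}$.

**Lemma 4.2.** *Let $\eta_1=\exp(-N^{c_0/3})$. For $x$ in any fixed compact subset of $X$ and all $V\in\mathcal S$,*
$$|\mathbf TV(x)|\le e^{\Lambda}\sup\{|V(y)|:y\in Y,\ d_\ell(x,y)\le4D\}+\eta_1\|V\|.\tag{4.9}$$

*Proof.* **First step (the weight).** On the plane spanned by Euclidean orthonormal vectors $e_1,e_2$, the sectional curvature of $g$ is
$$\mathrm{sec}=e^{-2\theta}\big(-\theta_{11}-\theta_{22}+\theta_1^2+\theta_2^2-|\nabla\theta|^2\big)\le-2e^{-2\theta}.$$
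Hence $\varphi(x,y)=d_\ell(x,y)^2/(4D^2)$ is smooth. Balls centred at $0$ are geodesically convex, so geodesics between points of $Y$ stay in a fixed ball.

On $X\times Y$ we have $\|\varphi\|_{C^4}\le\Lambda$. To see this, differentiate the geodesic covariantly with respect to its endpoints. Each derivative solves a Jacobi equation whose right side is polynomial in the earlier derivatives and in the derivatives of the curvature. The Dirichlet form of the Jacobi operator dominates $\int|J'|^2$, so induction bounds all these derivatives by $\Lambda$.

If $J$ is a Jacobi field along the geodesic from $x$ to $y$, parametrized by $[0,1]$, the second variation formula gives
$$\tfrac12\operatorname{Hess}_g d_\ell^2\,\big(J(0),J(1)\big)=\int_0^1|J'|^2+d_\ell^2|\mathrm{sec}||J^\perp|^2\ \ge\ \Lambda^{-1}\Big(\int_0^1|J'|^2+d_\ell^2|J^\perp(0)|^2\Big).$$
Write $\mathsf C(a,b)=a\otimes b+b\otimes a-(a\cdot b)I$. The Hessian for the product metric is
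$$\nabla^2\varphi-\mathsf C(\nabla\theta(x),\varphi_x)\oplus\mathsf C(\nabla\theta(y),\varphi_y).$$
The form $\mathsf C(\varphi_x,\varphi_x)$ is a positive constant times $d_\ell^2(|J^\parallel(0)|^2-|J^\perp(0)|^2)$. Take $\beta=-\nabla\theta(x)+\kappa\varphi_x$, with a sufficiently small $\kappa=\Lambda^{-1}$, and $\beta'=-\nabla\theta(y)$. Then $\widehat H=\nabla^2\varphi+\mathsf C(\beta,\varphi_x)\oplus\mathsf C(\beta',\varphi_y)$ satisfies
$$\widehat H_{yy}\ge\Lambda^{-1}\ \text{ everywhere},\qquad \widehat H\ge\Lambda^{-1}\ \text{ and }\ |\varphi_x|,|\varphi_y|\ge\Lambda^{-1}\ \text{ on }\{\varphi\ge\tfrac14\}.\tag{4.10}$$

For $s\ge1$, and $\tau_0\ge2$ to be chosen, put
$$\phi=\tau_0F_s(\varphi),\qquad\tau=\tau_0p_s(\varphi).$$
Thus $\nabla\phi=\tau\nabla\varphi$, and the derivatives of $\phi$ of orders $1$ to $4$ are bounded by $\Lambda\tau^{9/8}$.

**Second step (kernels).** Give $\mathcal S$ the norms $\|e^{-\phi(x,\cdot)}V\|_{L^2(Y)}$, and let $\|\cdot\|_{s,x}$ be the corresponding Hilbert–Schmidt norm of a vector valued functional. Let $\chi\in C_c^\infty(X)$ equal one near $X_0$ and near the given compact set. Put $W(x)V=\chi(x)\mathbf TV(x)$.

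By the Riesz theorem,
$$W(x)V=\int_Ye^{-\phi}f(x,y)V(y)\,dy,\qquad \|W(x)\|_{s,x}=\|f(x,\cdot)\|_{L^2(Y)},$$
where the rows of the matrix $e^\phi f(x,\cdot)$ belong to $\mathcal S$. In this proof $f$ denotes this kernel.

Let $P=e^\phi\mathcal M_1e^{-\phi}$ act in $x$ on columns, and let $Q=e^\phi\mathcal M_2^*e^{-\phi}$ act in $y$ on rows. Then $Q^*f=0$, and $Pf$ represents $\mathcal M_1W$. The orthogonal complement of $\ker Q^*$ is the closure of $QC_c^\infty(X\times Y)$. Hence
$$J(s):=\int\|W\|_{s,x}^2dx=\|f\|^2,\qquad I(s):=\int\|\mathcal M_1W\|_{s,x}^2dx=\inf_{h\in C_c^\infty}\|Pf+Qh\|^2.\tag{4.11}$$

**Third step (a Carleman estimate).** We claim that, for a suitable $\tau_0$ of the form $\Lambda$ and all $s\ge1$,
$$\int\tau^3|f|^2\le\Lambda\big(\|Pf+Qh\|^2+\|f\|^2\big).\tag{4.12}$$
Until $\tau_0$ is chosen, $\Lambda$ is independent of it. Put $A=\nabla-\nabla\phi$, $\bar A=\nabla+\nabla\phi$ and
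$$e_f=|\nabla_xf|^2+|\phi_x|^2|f|^2,\qquad e_h=|\nabla_yh|^2+|\phi_y|^2|h|^2.$$
Errors will be bounded by
$$\mathcal E=\Lambda\int\tau^{1/2}(e_f+e_h)+\tau^{11/4}|f|^2+\tau^{7/4}|h|^2 .$$
For a symmetric $2n\times2n$ matrix $H$ define
$$H[f,h]=H_{xx}(\nabla_xf,\nabla_xf)+H_{xx}(\phi_x,\phi_x)|f|^2+H_{yy}(\nabla_yh,\nabla_yh)+H_{yy}(\phi_y,\phi_y)|h|^2+2H_{xy}(A_xf,A_yh).$$

Suppose first that there are no lower order terms. The usual commutator identity is
$$\|Pf\|^2-\|P^*f\|^2=\int8\phi_{xx}(\nabla_xf,\nabla_xf)+8\phi_{xx}(\phi_x,\phi_x)|f|^2-2(\Delta_x^2\phi)|f|^2,$$
and likewise for $Q$ and $h$. Since $Q^*f=0$, we have $\langle Pf,Qh\rangle=\langle[Q^*,P]f,h\rangle$. Using $[\bar A_{y_j},A_{x_i}]=-2\phi_{x_iy_j}$, this equals
$$\int8\phi_{xy}(A_xf,A_yh)+4(\Delta_y\phi_x\cdot A_xf)\,h+4f\,(\Delta_x\phi_y\cdot A_yh)+(2\Delta_x\Delta_y\phi-8|\phi_{xy}|^2)fh .$$
No boundary terms occur, because $f$ has compact support in $x$ and $h$ has compact support.

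The principal parts are scalar, and the coefficient matrices of $\mathcal M_1$ and $\mathcal M_2$ act on different indices and variables. Lower order terms therefore add to these commutators only integrands bounded by
$$C(e_f+e_h)+\Lambda\tau^{9/8}(|f|+|h|)\big(e_f^{1/2}+e_h^{1/2}+|f|+|h|\big).$$
By Young's inequality,
$$\|Pf+Qh\|^2\ge\|P^*f\|^2+\|Q^*h\|^2+8\int\nabla^2\phi\,[f,h]-\mathcal E.$$

Next apply Rellich's identity in $x$,
$$\operatorname{div}\big(2(\beta\cdot\nabla u)\nabla u-\beta|\nabla u|^2\big)=2(\beta\cdot\nabla u)\Delta u+O(|\nabla\beta||\nabla u|^2),$$
to $u=e^\phi f$, and integrate against $e^{-2\phi}$. It gives
$$\Big|\int\mathsf C(\beta,\phi_x)(\bar A_xf,\bar A_xf)\Big|\le\tfrac1{16}\|P^*f\|^2+\mathcal E.$$
The mixed term on the left is $\int|\phi_x|^2\beta\cdot\nabla_x|f|^2$, which is bounded by $\mathcal E$ after integration by parts. The same applies to $h$ and $\beta'$. With $H=\tau\widehat H+\tau_0p_s'(\varphi)\nabla\varphi\otimes\nabla\varphi$ we obtain
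$$\|Pf+Qh\|^2\ge\tfrac12\|P^*f\|^2+8\int H[f,h]-\mathcal E.\tag{4.13}$$

Let $\vartheta$ be a cutoff function of $\varphi$, equal to $0$ for $\varphi\le\frac14$ and to $1$ for $\varphi\ge\frac12$. On its support $H'=H-\Lambda^{-1}\tau I$ is nonnegative by (4.10). With $\mathcal V=(A_xf,A_yh)$,
$$H'[f,h]=H'(\mathcal V,\mathcal V)+H'_{xx}(\phi_x,\nabla_x|f|^2)+H'_{yy}(\phi_y,\nabla_y|h|^2).$$
Multiply by $\vartheta$ and integrate the last two terms by parts. They contribute at most $\Lambda\int_{\varphi\ge1/4}\tau^{9/4}(|f|^2+|h|^2)$, which is bounded by $\mathcal E$ because of (4.10). On $\{\varphi\le\frac12\}$ we have $|H|\le\Lambda\tau$ and $H_{yy}\ge\Lambda^{-1}\tau$, so $H[f,h]\ge\Lambda^{-1}\tau e_h-\Lambda\tau e_f$ there. Together,
$$\int H[f,h]\ge\Lambda^{-1}\int\tau(e_f+e_h)-\Lambda\int_{\varphi\le1/2}\tau e_f-\mathcal E.\tag{4.14}$$

On $\{\varphi\le\frac34\}$ we have $\tau\le C\tau_0$, so Caccioppoli's inequality in $x$ gives
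$$\int_{\varphi\le1/2}e_f\le C\|P^*f\|\|f\|+\Lambda\tau_0^2\|f\|^2 .$$
The trace of the first inequality in (4.10) gives $\Delta_y\phi\ge\Lambda^{-1}\tau-\Lambda|\phi_y|$. Integrating $\tau|h|^2\Delta_y\phi$ by parts, we deduce
$$\int\tau^2|h|^2\le\Lambda\int\tau e_h+\mathcal E.$$
Also $\tau^3|f|^2\le\Lambda\tau e_f+C\tau_0^3|f|^2$ by (4.10). Combining these bounds with (4.13) and (4.14),
$$\int\tau(e_f+e_h)+\tau^3|f|^2+\tau^2|h|^2\le\Lambda\big(\|Pf+Qh\|^2+\tau_0^3\|f\|^2\big)+\mathcal E.$$
Now $\mathcal E$ is at most $\Lambda\tau_0^{-1/4}$ times the left side. Choosing $\tau_0=e^{C\ell}$ with $C$ large proves (4.12).

**Fourth step (raising the weight).** By (4.8), $0\le\partial_s\phi\le\Lambda s^{-2}\tau^2$. Differentiating the dual norm and using (4.11)–(4.12),
$$J'(s)=2\int(\partial_s\phi)|f|^2\le\Lambda s^{-2}\big(J(s)+I(s)\big).$$
Since $I$ is nondecreasing and $s^{-2}$ is integrable, $J(s)\le e^\Lambda(J(1)+I(s))$.

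Clearly $J(1)\le e^\Lambda$. The functional $\mathcal M_1W=[\mathcal M_1,\chi]\mathbf T$ is supported in a compact subset of $X'\cup X''$. By (4.6) with $r=\Lambda^{-1}$, and by (4.7),
$$|\mathcal M_1W(x)V|\le\Lambda\|V\|_{L^2(Y\cap\{\varphi(x,\cdot)\le1/4\})}+\Lambda\eta_0\|V\|.$$
We have $\phi\le\Lambda$ where $\varphi\le\frac14$, and $\phi\le\Lambda s$ everywhere. Hence $I(s)\le e^\Lambda+\eta_0^2e^{\Lambda s}$.

Take $s=N^{c_0/2}$. Then $J(s)\le e^\Lambda$. Moreover $\phi\ge0$ everywhere, and $\phi\ge s$ where $d_\ell\ge3D$. The interior estimate for the solution $\mathbf TV$ on a ball of radius $\Lambda^{-1}$ now gives (4.9). ∎

### 4.4 Upper bound for the order of the transfer operator

The factor $e^\Lambda$ in (4.9) must be replaced by a power of the radius. Put $r(x)=10^4De^{-\theta(x)}$ and $p(x)=p_\ell(|x|^2)$. By (4.8), $rp^j\to0$ as $\theta\to\infty$ for each $j$, uniformly in $\ell$.

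Identify functions on the unit sphere with their harmonic extensions in a variable $z$. Let $\mathcal N$ be multiplication by $m$ on spherical harmonics of degree $m$, and let $\nu_0=(n-2)/2$. We use the $H^{1/2}$ scalar product and the norms
$$(a,b)=\int_{S^{n-1}}a\cdot(\mathcal N+\nu_0)b,\qquad |a|_s=|(\mathcal N+1)^sa| .$$
For a solution $V$ of $\mathcal M_2$ in $B_{r(x)}(x)$, put $\mathbf v(x,z)=V(x+r(x)z)$. If $W(x)$ is a vector valued functional on these solutions, $\|W(x)\|$ now denotes its norm with respect to $|\mathbf v(x,\cdot)|$. Derivatives of $W$ in $x$ are taken with $V$ fixed.

**Lemma 4.3.** *If $\rho$ is small, there are $\theta_0$ and $C$, independent of $\ell$, with the following property. Let $W$ be of class $C^4$ and compactly supported in $X\cap\{\theta>\theta_0\}$, and let $W(x)$ be continuous for the supremum norm on $B_{2r(x)/3}(x)$. Then*
$$\int r^{-2}\|W\|^2dx\le C\int\|\mathcal M_1W\|^2dx.\tag{4.15}$$

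*Proof.* **First step (algebra).** For harmonic polynomials $a,b$ of degrees $m+1$ and $m$, one has $\int_{S^{n-1}}b\,\partial_{z_i}a=(2m+n)\int_{S^{n-1}}z_iab$. Hence $\partial_{z_i}$ is the adjoint of
$$Z_i=2z_i(\mathcal N+\nu_0)-|z|^2\partial_{z_i}.$$
The $Z_i$ commute, raise the degree by one, and satisfy $\sum Z_i^2=0$. Direct computation gives
$$[Z_i^*,Z_j]=2\delta_{ij}(\mathcal N+\nu_0)+2L_{ij},\qquad L_{ij}=z_j\partial_{z_i}-z_i\partial_{z_j}.$$
In degree $m$ it follows that
$$\sum_i|Z_ib|^2=\big(2m(m+\nu_0-1)+2n(m+\nu_0)\big)|b|^2\ge(m+1)^2|b|^2.\tag{4.16}$$

The form $\mathcal Q(v)=\sum_{i,j}([Z_i^*,Z_j]v_i,v_j)$ is nonnegative. To see this, use the Fischer product on polynomials, for which $z_i$ and $\partial_{z_i}$ are adjoint. It is proportional to our product on harmonics of degree $m$, and in it
$$\tfrac12\mathcal Q(v)=(m+\nu_0)|v|^2+|\operatorname{div}_zv|^2-\sum_{i,j}(\partial_{z_j}v_i,\partial_{z_i}v_j)\ge\nu_0|v|^2,$$
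because $\sum_{i,j}|\partial_{z_j}v_i|^2=m|v|^2$.

**Second step (the equation on the sphere).** The function $\mathbf v$ solves a system in $z$ which differs from $\Delta_z$ by lower order terms of size $O(\rho r)$. Its radial derivative on the sphere is therefore $(\mathcal N+r\mathsf K)\mathbf v$, where $\mathsf K$ and its first derivatives in the parameters $(x,r)$ are $O(\rho)$ on $H^{1/2}$ and on $H^{-1/2}$. The first bound is the $H^2$ estimate for the difference between $\mathbf v$ and the harmonic extension of its trace. The second follows by duality from the adjoint system.

The chain rule gives, on the sphere,
$$\partial_{x_i}\mathbf v=(r^{-1}Z_i^*-\theta_i\mathcal N+\mathsf K_i)\mathbf v,\qquad \mathsf K_i=(z_i-r\theta_i)\mathsf K.$$
This holds for solutions near the closed ball, whose traces are dense. Write $W(x)V=r^2(a(x),\mathbf v(x,\cdot))$, row by row. The density $a$ is regular in $z$, since $W(x)$ is carried by a smaller ball. Differentiation of $W$ corresponds to the operator
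$$\mathcal D_i+r^{-1}Z_i+\mathsf K_i^*,\qquad \mathcal D_i=\partial_{x_i}-\theta_i(\mathcal N+2),$$
acting on $a$. Since $[\mathcal D_i,r^{-1}Z_j]=0$ and $\sum Z_i^2=0$, the functional $\mathcal M_1W$ is represented by $\mathcal Pa+\mathcal Ra$, where
$$\mathcal P=2\mathcal B+r^2\sum_i\mathcal D_i^2,\qquad \mathcal B=r\sum_iZ_i\mathcal D_i,\qquad |\mathcal Ra|\le C\rho\,r\big(|a|_1+r|\nabla a|\big).\tag{4.17}$$

**Third step (the main term).** Let $a$ have degree $m$, and put $b=ra$ and $A^\pm=\nabla\pm(m+1)\nabla\theta$. Then
$$\mathcal Ba=\sum Z_iA_i^-b,\qquad \mathcal B^*a=-\sum Z_i^*A_i^+b.$$
Since $[A_i^+,A_j^-]=-2(m+1)\theta_{ij}$, integration by parts gives
$$\|\mathcal Ba\|^2-\|\mathcal B^*a\|^2=\int\mathcal Q(A^+b)+2(m+1)\sum_{i,j}\theta_{ij}(Z_ib,Z_jb).\tag{4.18}$$
As $\nabla^2\theta\ge2pI$, the second term is at least $4p(m+1)^3|b|^2$ by (4.16).

For the first term, use $\mathcal Q\geq0$ and $p\ge\frac12$. For $0<\sigma\le\frac12$,
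$$\mathcal Q(A^+b)\ge\frac\sigma p\mathcal Q(A^+b)\ge\frac\sigma{2p}\mathcal Q(\nabla b)-C\sigma p(m+1)^3|b|^2.$$
Because $L_{ij}=-L_{ji}$,
$$\int p^{-1}\sum(L_{ij}\partial_ib,\partial_jb)=-\int\sum\partial_j(p^{-1})(L_{ij}\partial_ib,b),$$
which is bounded in absolute value by $Cm\int|\nabla b||b|$. Hence
$$\int p^{-1}\mathcal Q(\nabla b)\ge\int(m+\nu_0)p^{-1}|\nabla b|^2-Cpm|b|^2.$$
Fix $\sigma$ small. Since $\mathcal B$ shifts the degree by one, we may sum (4.18) over $m$ and obtain
$$\|\mathcal Ba\|^2-\|\mathcal B^*a\|^2\ge c\int r^2\big(p^{-1}|\nabla a|_{1/2}^2+p|a|_{3/2}^2\big).\tag{4.19}$$

**Fourth step (the other terms).** Give order one to each of $\partial_{x_i}$, $\mathcal N$, $Z_i$ and $Z_i^*$. Since $[\mathcal N,Z_i]=Z_i$, the operator $[\mathcal P^*,\mathcal P]-4[\mathcal B^*,\mathcal B]$ has order at most three. Its coefficients and their derivatives are $O(r^3p^C)$.

It contains at most two $x$-derivatives. Indeed, the mixed terms contain a factor $Z_i$ or $Z_i^*$, and $r^2\sum\mathcal D_i^2$ has the same principal part in $x$ as its adjoint. Its quadratic form is therefore bounded by
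$$C\int r^3p^C\big(|\nabla a|_{1/2}^2+|a|_{3/2}^2\big).$$
If $\theta_0$ is large, this is absorbed by (4.19). Thus $\|\mathcal Pa\|^2\ge\|\mathcal Pa\|^2-\|\mathcal P^*a\|^2$ controls the right side of (4.19). For small $\rho$ it also absorbs $\mathcal Ra$. Since $r|a|=r^{-1}\|W\|$, this proves (4.15). ∎

*Proof of Proposition 3.4.* Put $F_\infty(t)=\int_0^t1/\mathsf e$, which tends to infinity as $t\to1$. Choose $\frac9{16}<t_1<t_2<1$ with $F_\infty(t_1)$ large. Then choose a fixed $\ell_0$ with $F_\infty-F_{\ell_0}\le1$ on $[0,t_2]$. Take $\ell=c_1\log N$.

Where $|x|^2\ge t_1$, we have $\theta>\theta_0$, and $|\nabla r|$ is as small as we wish. The set in (4.9) is then contained in $B_{r(x)/100}(x)$. Where $t_1\le|x|^2\le t_2$, the same is true of the set for $\ell_0$. There (4.9) holds on this ball with a constant in place of $e^\Lambda$.

**Local approximation.** Extend $\mathcal M_2$ to a large ball by cutting off its lower order terms. For small $\rho$ it has a bounded Dirichlet inverse $\mathsf G$. Given $x_i$, put $r_i=r(x_i)$. Cutting off a solution $V$ in $B_{r_i/2}(x_i)$ shows that $V=\mathsf Gh$ in $B_{r_i/4}(x_i)$, with $h$ supported in $\{0.3r_i<|y-x_i|<0.45r_i\}$.

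Apply the first part of Lemma 4.1 with $H'$ the sources in this shell, $H$ the sources in a fixed ball outside $\overline Y$, and $H_0=L^2(B_{r_i/4}(x_i))$. A chain of $O(\ell)$ balls for the adjoint system gives $\beta\ge\Lambda^{-1}$ and $C_*\le\Lambda$. Taking $s=\eta_1^{1/2}$, we obtain a linear map $V\mapsto E_iV\in\mathcal S$ such that, when $\sup_{B_{r_i/2}(x_i)}|V|\le1$,
$$\sup_{B_{r_i/8}(x_i)}|E_iV-V|\le\Lambda\eta_1^{1/\Lambda},\qquad\|E_iV\|\le\Lambda\eta_1^{-1/2}.$$
Since $\Lambda\le N^{c_0/10}$, the number $e^\Lambda\eta_1^{1/\Lambda}$ is negligible.

**Application of Lemma 4.3.** Fix $\chi\in C_c^\infty(X\cap\{t_1<|x|^2<10\})$ equal to one near $X_0\cap\{|x|^2\ge t_2\}$. Cover its support by balls $B_{r_i/100}(x_i)$ with bounded overlap, and take a subordinate partition of unity with $|\nabla^j\chi_i|\le Cr_i^{-j}$. Define
$$W(x)V=\sum_i\chi_i(x)\,\mathbf TE_iV(x).$$
By (4.9), the solutions $\mathbf TE_iV$ differ negligibly on overlaps, together with their derivatives. Hence $\|\mathcal M_1W\|$ is negligible. In the same way, $W(x)V-\mathbf TV(x)$ is negligible for $V\in\mathcal S$.

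On the support of $\nabla\chi$ we have $\|W\|+\|\nabla W\|\le Cr^{-2}$. Where $|x|^2\le t_2$ this follows from (4.9) for $\ell_0$, and elsewhere it follows from (4.6). Lemma 4.3, applied to $\chi W$, gives
$$\big\|\,r^{-1}\chi\|W\|\,\big\|_{L^2}\le Ce^{2F_\ell(10)}.$$
Put $r_*=e^{-F_\ell(8.5)}$. This is small, and $r_*\ge N^{-1/2}$ if $c_1$ is small. Since $F_\ell(t)=F_\ell(1)+\ell(t-1)$ for $t\ge1$, we have $2F_\ell(10)\le\frac52F_\ell(8.5)$. On a fixed neighbourhood of $x_0$ we have $\chi=1$ and $r\le Cr_*$. There
$$|\mathbf TV(x)|\le A(x)\,r_*^{-3/2}\sup_{B_{Cr_*}(x)}|V|+\eta\|V\|,\qquad\|A\|_{L^2}\le C.\tag{4.20}$$

**Return to displacements.** In the original variables (4.20) keeps its form, with balls of some radius $r'=Cr_*$. Fix $x$ near $x_0$ and $u=G_2f$. Let $\psi_1$ and $\psi_2$ be the Newtonian potentials of $\Pi u$ restricted, respectively, to $B_{8r'}(x)$ and to the rest of a fixed ball containing $\overline Y$. Let $\psi_3$ be the Taylor polynomial of $\psi_2$ at $x$ of degree $\lfloor N^{c}\rfloor$, which is harmonic.

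By Lemma 3.1(c), $\psi=\psi_1+\psi_2-\psi_3$ gives $V=(u-\nabla\psi,\psi)\in\mathcal S$ with $\Xi V=u$. In $B_{r'}(x)$,
$$|\psi_1|+|\nabla\psi_1|\le C\sup_{B_{16r'}(x)}|u|,$$
and $\psi_2-\psi_3$ is negligible in $C^1$. Moreover $\|V\|\le N^{CN^c}\|f\|$, so $\eta\|V\|$ is negligible if $c$ is small. Now (4.20) and (4.5) give (3.4) with radius $16r'$. ∎

### 4.5 Rigidity

*Proof of Proposition 3.5.* In the first three steps $u_j=G_jf$ with $\|f\|\le C$. All functions considered there are bounded in a high $C^l$ norm. By interpolation, if one of them is small, so are the derivatives of it that we use. We write $\approx$ for equality up to a small error. Let
$$L_j(\xi)=\mu_j|\xi|^2I+(\lambda_j+\mu_j)\xi\otimes\xi.$$

**First step (a first order relation).** By Lemma 3.3, after shrinking $O$, there are bounded sources $f^l$ such that the 1-jets of $G_2f^l$ form a uniformly nondegenerate basis throughout $O$. Let $c_l(x)$ be the coordinates of the 1-jet of $u_2$ in this basis.

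Apply (3.4) at $x$ to the source $f-\sum c_l(x)f^l$. Its image under $G_2$ is $O(r^2)$ in $B_r(x)$. Hence $\Psi u_1-\sum c_l\Psi G_1f^l$ is $O(r^{1/2})$ in $L^2(O)$, and so it is small. Thus $\Psi u_1(x)$ is, up to a small error, a linear function of the 1-jet of $u_2$ at $x$. In particular
$$u_1\approx B(x)u_2+\Gamma(x)\nabla u_2,\tag{4.21}$$
with $B$ and $\Gamma$ independent of $f$.

**Second step ($\Gamma\approx0$).** Choose $u_2$ with zero 1-jet at $x$ and any Hessian allowed by the equation. Then $\operatorname{div}u_1(x)$ and $du_1(x)$ are small. By (4.21), so are the divergence and the exterior derivative of $\Gamma(x)\nabla u_2$ at $x$. By compactness of the range of $(\lambda_2,\mu_2)$, it suffices to show that their exact vanishing forces $\Gamma(x)=0$.

In that case both expressions factor through the principal part of $\mathcal L_2$. So there are a linear map $\Theta:\mathbb R^n\to\bigwedge^2\mathbb R^n$ and a vector $e$ such that, for all $\xi,a\in\mathbb R^n$,
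$$\xi\wedge\Gamma(a\otimes\xi)=\Theta L_2(\xi)a,\qquad \xi\cdot\Gamma(a\otimes\xi)=e\cdot L_2(\xi)a.$$
Since $L_2(\xi)$ is invertible for $\xi\ne0$, the first identity gives $\xi\wedge\Theta a'=0$ for all $\xi$ and $a'$. As $n\ge3$, $\Theta=0$. Therefore $\Gamma(a\otimes\xi)=(e'\cdot a)\xi$ for some vector $e'$. The second identity becomes
$$|\xi|^2e'=\mu_2|\xi|^2e+(\lambda_2+\mu_2)(\xi\cdot e)\xi.$$
Taking $\xi\perp e$ and then $\xi=e$ gives $e=e'=0$. Hence $u_1\approx Bu_2$.

**Third step (the coefficients).** Now $\mathcal L_1(Bu_2)\approx0$. By Lemma 3.3 for 2-jets,
$$\mathcal L_1\circ B\approx B'\mathcal L_2,\qquad B'=L_1(e_1)BL_2(e_1)^{-1},\tag{4.22}$$
coefficient by coefficient. For complex $\zeta$ with $\zeta\cdot\zeta=0$, the principal symbols give
$$(\lambda_1+\mu_1)\,\zeta\otimes B^T\zeta\approx(\lambda_2+\mu_2)\,B'\zeta\otimes\zeta.$$
In the case of equality, every null vector is an eigenvector of $B^T$ and of $B'$. The null cone is irreducible and spans $\mathbb C^n$, so both matrices are then scalar. By linearity, $B\approx bI$ and $B'\approx b'I$ for some functions $b,b'$.

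Apply (4.22) to constant vectors. It shows that the matrix
$$(\lambda_1+\mu_1)\nabla^2b+\nabla\lambda_1\otimes\nabla b+\nabla b\otimes\nabla\mu_1$$
is scalar up to a small error. Thus $\nabla^2b\approx\sigma I+\mathsf A(x)\nabla b$, with $\sigma=\Delta b/n$ and $\mathsf A$ bounded in $C^1$. Taking the divergence shows that $(n-1)\nabla\sigma$ is a bounded linear function of $(\sigma,\nabla b)$, up to a small error.

The ball $O$ contains a ball of good points, where $b\approx1$ by (3.3). Gronwall's inequality for $(\nabla b,\sigma)$ along segments gives $b\approx1$ in $O$.

Consequently $\mathcal L_1\approx b'\mathcal L_2$, and so $\mathbf m_1\approx b'\mathbf m_2$. Applying both operators at $x$ to the field $y\mapsto y-x$ gives $(n\lambda_2+2\mu_2)\nabla b'\approx0$. At good points $b'\approx1$. We conclude that
$$\mathbf m_1\approx\mathbf m_2\quad\text{and}\quad|G_1f-G_2f|\le CN^{-c}\|f\|\qquad\text{in }O.\tag{4.23}$$

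**Fourth step (recovery of (3.3)).** In a smaller ball, (3.4) and the interior estimate give
$$|G_1f(x)|\le Cr^{-(n+3)/2}\sup_{B_{2r}(x)}|G_2f|+\eta\|f\|.\tag{4.24}$$
Fix $f$, $x$ and $\delta\ge4r$, and put $S=\sup_{B_\delta(x)}|G_2f|$. Lemma 3.3 gives $f'$ with $\|f'\|\le C\delta^{-n}S$ such that $G_2f'$ and $G_2f$ have the same $n$-jet at $x$. Then $|G_2(f-f')|\le C(r/\delta)^{n+1}S$ in $B_{2r}(x)$. Use (4.24) for $f-f'$ and (4.23) for $f'$:
$$|G_1f(x)-G_2f(x)|\le C\delta^{-n-1}(r+N^{-c})S+\eta\|f\|.$$
With $\delta=N^{-c'}$ and $c'$ small, this is (3.3). ∎

## 5. An inclusion in an unknown body

The argument also removes the assumption of a known background from the inclusion problem. Here we prove uniqueness only.

**Theorem 5.1.** *For $j=1,2$ let $D_j\Subset\Omega$ be an open set with smooth boundary such that $\Omega\setminus\overline{D_j}$ is connected. Let $\mathbf m_j$ satisfy (2.1) and be of class $C^k$ up to the boundary in $D_j$ and in $\Omega\setminus\overline{D_j}$. Suppose that its two traces differ at every point of $\partial D_j$. If $\mathcal C_1=\mathcal C_2$, then $D_1=D_2$ and $\mathbf m_1=\mathbf m_2$.*

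*Proof.* A solution which vanishes on one side of a smooth interface has zero Cauchy data on the other side. So unique continuation holds across $\partial D_j$, and the construction of Lemma 3.2 applies.

Let $\mathcal G$ be the component of $\Omega_0\setminus(\overline{D_1}\cup\overline{D_2})$ containing $B^*$. The proofs of Lemma 3.3 and of Propositions 3.4 and 3.5 use regularity only near $x_0$ and along paths joining it to $B^*$. Elsewhere they use only the boundedness of $G_j$. They therefore apply in $\mathcal G$, for this fixed pair and arbitrary $N$.

Thus $\mathbf m_1=\mathbf m_2$ and $G_1f=G_2f$ in $\mathcal G$ for $f\in L^2(B^*)$. By symmetry and unique continuation, the second equality holds for all $f$ in the closure $\mathcal F$ of $C_c^\infty(\mathcal G)$ in $H^{-1}(\Omega_0)$. Hence $\mathcal A(G_1f,G_2f')=0$ for $f,f'\in\mathcal F$.

Suppose $D_1\ne D_2$. After exchanging indices, $\mathcal G$ is a proper subset of the connected set $\Omega_0\setminus\overline{D_2}$. It therefore has a boundary point $P\in\partial D_1\setminus\overline{D_2}$. Construct the oscillating fields of Section 4.1 on the inner side of $\partial D_1$ near $P$, and extend them in $H^1$ with support near $P$. Correct their errors on the inner side by means of $G_j$. The resulting fields belong to $G_j\mathcal F$.

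The second step of the proof of Lemma 3.2 now shows that the inner traces of $\mathbf m_1$ and $\mathbf m_2$ agree at $P$. So do the outer traces, and $\mathbf m_2$ is continuous at $P$. This contradicts the jump of $\mathbf m_1$. Hence $D_1=D_2=:D$.

Finally let $\mathcal L_1u=0$ in $D$, and extend $u$ to an element of $H_0^1(\Omega_0)$. Then $f=\mathcal L_1u$ annihilates $H^1_0(D)$, so $f\in\mathcal F$ and $G_2f=u$ outside $D$. Subtracting the weak formulations shows that $u$ and $G_2f$ have the same Cauchy data on $\partial D$. The roles of the two media can be exchanged, so their Cauchy data spaces on $\partial D$ coincide. Theorem 2.1, applied to each component of $D$, completes the proof. ∎
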